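# Strong maximum principle for nonsmooth hypersurfaces in contact subriemannian manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the strong maximum principle for horizontal ($p$-) mean curvature with no regularity assumption on either hypersurface. The ambient space is any contact subriemannian manifold of dimension at least five. If a variational subsolution touches a supersolution, then the contact set is locally a whole boundary sheet separating them. In particular, two nested perimeter minimizers coincide near every point where their boundaries meet. No regularity theory, monotonicity formula or symmetry is used. As applications, we obtain the strong maximum principle for weak solutions of the $p$-mean curvature equation, and we show that a minimizer in a Heisenberg group is the only solution of its own Plateau problem in every smaller domain.

## 1. Introduction and statement of the results

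Hopf's strong maximum principle (SMP) was extended by Bony [Bo] to operators of Hörmander type. Cheng, Chiu, Hwang and Yang [CCHY] used Bony's theorem to treat the horizontal mean curvature of smooth hypersurfaces. Under a rank condition, they proved the SMP at nonsingular touching points. In the presence of isometric translations, they also proved it at isolated singular points. Here a point is *singular* if the tangent space contains the horizontal distribution. They left the general singular case open.

The solutions produced by variational methods are only sets of finite perimeter, so one needs an SMP for hypersurfaces that may have no tangent plane at the touching point. For Euclidean area minimizers this is a theorem of Moschen [Mo] and Simon [Si]. Solomon–White [SW] and Ilmanen [I2] treated stationary hypersurfaces. The results for two singular hypersurfaces rest on the Euclidean regularity theory. For the Heisenberg groups $H_n$, the published results known to us either assume some initial regularity, as in [CCM], or give partial information, such as the height estimate of [MV]. We know of no earlier SMP for arbitrary perimeter minimizers in a non-Riemannian subriemannian manifold. We prove one here without passing through regularity.

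Let $M^{2n+1}$ carry a contact distribution $\xi$, a smooth metric on $\xi$, and a smooth volume $dx$. No compatibility among them is assumed. Examples are $H_n$, the Heisenberg cylinder of [CCHY], and all strictly pseudoconvex pseudohermitian manifolds. The perimeter of $E$ in an open set $O$ is
$$P(E,O)=\sup\Big\{\int_E\operatorname{div}Y\,dx:\ Y\in C_c^1(O,\xi),\ |Y|\le1\Big\}.$$
The sets $E,F,G$ below have locally finite perimeter in an open set $\Omega$, and inclusions between them hold up to null sets. We write $\overline E$ for the support of $\chi_E\,dx$ in $\Omega$. Then $\partial E:=\overline E\cap\overline{E^c}$ is the support of the perimeter measure.

**Definition 1.1.** Let $H$ be a function on $\Omega$. Consider the inequality
$$P(E,O)-\int_{E\cap O}H\,dx\ \le\ P(E',O)-\int_{E'\cap O}H\,dx,\qquad E\triangle E'\Subset O\Subset\Omega .$$
We call $E$ an *$H$-subminimizer* if it holds for all $E'\subset E$, an *$H$-superminimizer* if it holds for all $E'\supset E$, and an *$H$-minimizer* if it holds for all $E'$.

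These are the variational forms of the conditions that the mean curvature, for the outward normal, be $\le H$, $\ge H$ and $=H$.

**Theorem A.** *Suppose $n\ge2$, and let $H$ be locally Lipschitz for a Riemannian metric on $M$. Let $E\subset F$, where $E$ is an $H$-subminimizer and $F$ is an $H$-superminimizer in $\Omega$. Put $K=\overline E\cap\overline{F^c}$. Then every $x_0\in K$ has a neighborhood $O$ in which there is a set $G$ of finite perimeter with*
$$E\subset G\subset F,\qquad \partial G\cap O=K\cap O .$$

Thus contact never occurs along a thin set. For two-sided minimizers we can also exclude further sheets accumulating at $x_0$. Call $E$ *almost minimizing* if, for some constant $\Lambda$,
$$P(E,O)\le P(E',O)+\Lambda|E\triangle E'|\qquad\text{whenever }E\triangle E'\Subset O\Subset\Omega .$$

**Theorem B.** *In Theorem A, assume also that $E$ and $F$ are almost minimizing. Then $E=F$ near every point of $\partial E\cap\partial F$.*

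*This applies in particular if $E$ is an $H_1$-minimizer and $F$ is an $H_2$-minimizer, with $H_1\le H\le H_2$ bounded. So any two nested perimeter minimizers coincide near each point where their boundaries meet.*

We next specialize to graphs in $H_n=\mathbb R^{2n}\times\mathbb R$, with coordinates $(z,t)$ and $z=(x,y)$. The contact form is $\Theta=dt+\sum(x_jdy_j-y_jdx_j)$. Put $z^\perp=(-y,x)$. The $p$-mean curvature of a graph $t=u(z)$ is
$$\mathcal H(u)=\operatorname{div}\frac{\nabla u+z^\perp}{|\nabla u+z^\perp|}.$$
For $u\in C^0\cap W^{1,1}_{\rm loc}$, we say that $\mathcal H(u)\ge h$ *weakly* if there is a measurable field $N$ with
$$|N|\le1,\qquad N\cdot(\nabla u+z^\perp)=|\nabla u+z^\perp|\ \text{ a.e.},\qquad \operatorname{div}N\ge h\ \text{ in distributions}.$$
The reverse inequality is defined in the same way. By the Hahn–Banach theorem, the continuous weak solutions of [CHY] satisfy both.

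**Corollary C.** *Let $n\ge2$, let $\mathcal D\subset\mathbb R^{2n}$ be a domain, and let $h$ be locally Lipschitz. Suppose $u\le v$ belong to $C^0\cap W^{1,1}_{\rm loc}(\mathcal D)$ and $\mathcal H(v)\le h\le\mathcal H(u)$ weakly. Then either $u<v$ everywhere or $u\equiv v$.*

Nothing is assumed about the singular sets. For $C^2$ functions it suffices that the inequalities hold at nonsingular points.

**Corollary D.** *Let $E$ minimize perimeter in $\Omega\subset H_n$, $n\ge2$. If $E\triangle E'\Subset O\Subset\Omega$ and $P(E',O)=P(E,O)$, then $E'=E$.*

The restriction $n\ge2$ is necessary. As observed in [CCHY], the $p$-minimal graphs $t=xy$ and $t=xy+y^2$ in $H_1$ touch along a line in a nonsingular region. Our results do not cover nonsmooth hypersurfaces that are merely stationary, and they need a Lipschitz function between the two curvatures.

The proof of Theorem A interpolates between $\chi_E$ and $\chi_F$. We minimize total variation plus a quadratic term whose weight vanishes exactly on $K$. The minimizer $U$ is a limit of smooth solutions of a regularized equation. Two estimates for these solutions are uniform in the regularization: a differential inequality for the gradient (Section 2) and a Sobolev inequality on the graph (Section 3). Both use $n\ge2$. They show that a suitable function $\zeta(U)$, with $\zeta(0)=\zeta(1)=0$, is continuous across $K$. This forces a level set of $U$ to have its boundary in $K$ (Section 4).

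Several ingredients have classical models.

- The gradient estimate follows the scheme of Bombieri, De Giorgi and Miranda [BDM].
- Replacing singular level sets by a smooth graph is elliptic regularization [I1]. Riemannian approximation is standard in this subject; see [CCM] and, recently, [BFF].
- The interpolating functional is a degenerate version of the total variation denoising functional; compare [CCN].
- Adding the vertical derivative to a Bochner formula is an idea of Baudoin and Garofalo [BG].
- Deriving a Sobolev inequality from minimality and a filling goes back to Federer and Fleming [FF]. Our filling uses an elementary variant of the homotopy formulas for Rumin's complex [Ru, BFP].

## 2. Regularized graphs and a differential inequality

Theorems A and B are local. By Darboux's theorem and a dilation, we may assume that $x_0=0\in H_n$, that $\xi=\ker\Theta$, and that $\overline{B_6}\subset\Omega$. Here $B_r$ is the gauge ball of radius $r$ centered at $0$.

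View $H_n$ as the standard contact sphere $S=S^{2n+1}$ minus a point. Extend the metric, the volume and the contact form $\Theta$ from $B_6$ to $S$. Let $T$ be the Reeb field, and put $Q=2n+2$.

Fix $0<\varepsilon\le1$. Let $X_1,\dots,X_{2n}$ be a local orthonormal frame of $\xi$, and put $X_0=\varepsilon T$. Indices run from $0$ to $2n$, and repeated indices are summed. We have
$$[X_i,X_j]=c_{ij}T+\gamma_{ij}^kX_k,\qquad [T,X_j]=\gamma_j^kX_k,\qquad c_{0j}=0 .$$
These coefficients, the divergences of $X_i$ and $T$, and their first derivatives are bounded independently of $\varepsilon$.

Write $D\varphi=(X_i\varphi)X_i$, and write $\nabla\varphi$ for the horizontal gradient. For a smooth function $U$, set
$$p=DU,\quad \tau=TU,\quad W=\sqrt{\varepsilon^2+|p|^2},\quad \nu=\frac pW,\quad \alpha=\frac\tau W,\quad \Pi=I-\nu\otimes\nu,$$
$$\delta\varphi=\Pi^{1/2}D\varphi,\qquad \mathcal L\varphi=\operatorname{div}\big(W^{-1}\Pi D\varphi\big).$$
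Thus $|\delta\varphi|$ is the length of the tangential gradient on the graph of $U/\varepsilon$. We study the equation
$$\operatorname{div}\nu=h(x,U).\tag{2.1}$$

Put $\langle\alpha\rangle=(1+\alpha^2)^{1/2}$. For $a\in(0,1)$, define $\Phi$ by
$$\Phi(0)=1,\qquad \Phi'(0)=0,\qquad \Phi''=(1-a)\langle\alpha\rangle^{a-3}.$$
Then $\Phi\ge1$, $\Phi'$ is bounded, and $\Phi$ is comparable to $\langle\alpha\rangle$. Moreover,
$$\Phi_*:=\Phi-\alpha\Phi'=\langle\alpha\rangle^{a-1}.$$
We measure the gradient of $U$ by
$$\rho=W\Phi(\alpha),\qquad f=\log\rho .$$
Note that $W\le\rho\le C(W+|\tau|)$.

**Lemma 2.1.** *Suppose $n\ge2$. There is $a\in(0,1)$, depending only on the structure, with the following property. Let $U$ be a smooth solution of (2.1) with $h_u\ge0$. Suppose the derivatives $X_ih$ and $Th$ in the variable $x$ are bounded by $L_0$ along $(x,U(x))$. Then*
$$\mathcal L\rho\ \ge\ C^{-1}\Phi^{1+a}+h_u(\rho-\varepsilon)-C|\delta f|-C,\tag{2.2}$$
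*where $C$ depends only on the structure and $L_0$.*

*Proof.* Put $p_{ij}=X_ip_j$ and
$$A=W^{-1}\Pi^{1/2}(p_{ij})\Pi^{1/2},\qquad \mathcal N=|A|+|\delta\log W|+\langle\alpha\rangle .$$
We use the relations
$$X_i\nu_k=W^{-1}\Pi_{kl}p_{il},\qquad X_iW=\nu_lp_{il},\qquad p_{il}=p_{li}+c_{il}\tau+O(W).\tag{2.3}$$
Since $p_{li}=p_{lm}\Pi_{mi}+\nu_iX_lW$, they give $X_i\nu_k=O(\mathcal N)$. Consequently, a vector field whose components in the frame $X_i$ are smooth functions of $(x,\nu)$, with uniform bounds, has divergence $O(\mathcal N)$.

Apply the identity $Y(\operatorname{div}\nu)=\operatorname{div}[Y,\nu]+\nu(\operatorname{div}Y)$ with $Y=T$ and with $Y=X_k$. We obtain
$$\mathcal L\tau=h_u\tau+O(\mathcal N),\tag{2.4}$$
$$\mathcal Lp_k=h_up_k-X_i(\alpha\Pi_{ij}c_{kj})-T(c_{ki}\nu_i)+O(\mathcal N).\tag{2.5}$$

Put $e_j=\nu_kc_{kj}$. Then $e\perp\nu$, so $\Pi e=e$. First,
$$\nu_kT(c_{ki}\nu_i)=W^{-1}e\cdot D\tau+O(1)=e\cdot D\alpha+\alpha\,e\cdot D\log W+O(1).$$
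Second, (2.3) gives $e_k\nu_iX_i\nu_k=e\cdot D\log W+\alpha|e|^2+O(1)$. Hence
$$\begin{aligned}
\nu_kX_i(\alpha\Pi_{ij}c_{kj})&=X_i(\alpha e_i)-\alpha\Pi_{ij}c_{kj}X_i\nu_k\\
&=e\cdot D\alpha-\alpha\,e_k\nu_iX_i\nu_k+O(|\alpha|)\\
&=e\cdot D\alpha-\alpha\,e\cdot D\log W-\alpha^2|e|^2+O(|\alpha|).
\end{aligned}$$
As $\mathcal LW=\nu_k\mathcal Lp_k+|A|^2$, it follows from (2.5) that
$$\mathcal LW=|A|^2+\alpha^2|e|^2-2e\cdot D\alpha+h_u\frac{|p|^2}{W}+O(\mathcal N).\tag{2.6}$$

The antisymmetric part of $A$ is $\frac\alpha2\Pi^{1/2}c\,\Pi^{1/2}+O(1)$. Therefore
$$|A|^2\ge\tfrac14\big(|c|^2-2|e|^2\big)\alpha^2-C\langle\alpha\rangle .\tag{2.7}$$
Let $\pm i\omega_1,\dots,\pm i\omega_n$ be the nonzero eigenvalues of $c$. Then $|c|^2=2\sum\omega_j^2$ and $|e|^2\le\max\omega_j^2$. Since $n\ge2$ and $\xi$ is contact,
$$\tfrac14\big(|c|^2-2|e|^2\big)\ge2c_0$$
for a constant $c_0>0$.

The chain rule gives $\mathcal L\rho=\Phi_*\mathcal LW+\Phi'\mathcal L\tau+\Phi''|\delta\alpha|^2$. Also $|e\cdot D\alpha|\le|e||\delta\alpha|$. By (2.4) and (2.6),
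$$\mathcal L\rho\ge\Phi''|\delta\alpha|^2+\Phi_*\big(|A|^2+\alpha^2|e|^2-2|e||\delta\alpha|\big)+h_u(\rho-\varepsilon)-C\mathcal N .\tag{2.8}$$
We have
$$2\Phi_*|e||\delta\alpha|\le(1-a)\Phi''|\delta\alpha|^2+(1-a)^{-2}\Phi_*|e|^2\langle\alpha\rangle^2 .$$
Use this, and apply (2.7) to $(1-a)|A|^2$. For a sufficiently small fixed $a$, the first two terms in (2.8) are then at least
$$a\Phi''|\delta\alpha|^2+a\Phi_*|A|^2+c_0\Phi_*\alpha^2-C\langle\alpha\rangle .$$

Finally, $|\delta\log W|\le|\delta f|+C|\delta\alpha|/\langle\alpha\rangle$. Young's inequality therefore gives
$$C\mathcal N\le a\Phi''|\delta\alpha|^2+a\Phi_*|A|^2+C'|\delta f|+C'\langle\alpha\rangle .$$
Since $\Phi_*\alpha^2\ge\langle\alpha\rangle^{1+a}-1$, the multiples of $\langle\alpha\rangle$ can be absorbed. This proves (2.2). ∎

**Lemma 2.2.** *If $h$ is smooth on $S\times\mathbb R$ and $\inf h_u>0$, then (2.1) has a smooth solution on $S$.*

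*Proof.* Use the continuity method for the right-hand sides $sh+(1-s)u$, $0\le s\le1$. The maximum principle bounds $U$. Evaluating (2.2) at a maximum of $\rho$ bounds $DU$. For fixed $\varepsilon$ the equation is then uniformly elliptic, and the classical estimates [GT, Chapters 6 and 13] give closedness. Openness holds because $\mathcal L-h_u$ is invertible. ∎

## 3. A Sobolev inequality and a gap estimate for the gradient

Throughout this section, $U$ is a smooth solution of (2.1). We assume that, along $(x,U(x))$ for $x\in B_3$,
$$|h|,\ |X_ih|,\ |Th|\le L_0,\qquad h_u\ge\mu(x),\qquad 0\le\mu\le L_0 .\tag{3.1}$$
Constants depend only on the structure and $L_0$. Put
$$d\sigma=\varepsilon^{-1}W\,dx,\qquad q=\frac Q{Q-1}.$$
The smallest eigenvalue of $\Pi$ is $\varepsilon^2/W^2$, and $\nu$ is an eigenvector for it. Hence
$$|D\varphi|\,dx\le|\delta\varphi|\,d\sigma,\qquad dx\le d\sigma,\qquad |\delta U|\le\varepsilon .\tag{3.2}$$

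**Lemma 3.1.** *If $\varphi\ge0$ is Lipschitz with compact support in $B_2\cap\{|\nu|>\frac12\}$, then*
$$\Big(\int\varphi^q\,d\sigma\Big)^{1/q}\le C\int(|\delta\varphi|+\varphi)\,d\sigma .$$

*Proof.* We may take $\varphi$ smooth. Let $dS$ be the measure on the level sets of $U$ for which
$$\int g|DU|\,dx=\int ds\int_{U=s}g\,dS .$$

*Step 1: an isoperimetric inequality on a level set.* Let $\Sigma$ be a compact domain with smooth boundary in $\{U=s\}\cap B_2\cap\{|\nu|>\frac12\}$. Consider the $1$-form with measure coefficients
$$\beta=\chi_\Sigma\,d\chi_{\{U>s\}} .$$
Let $m=\int_\Sigma dS$, and let $b$ be the total mass of $|d\beta|_\varepsilon$, in the notation of Appendix B. The mass of $|\beta|_\varepsilon$ is comparable to $m$. We claim that
$$m^{\frac{Q-2}{Q-1}}\le C(b+m).\tag{3.3}$$
We may assume $b\le m^{(Q-2)/(Q-1)}$.

Write $\beta=dV+R$ as in Lemma B.1. Then $V$ tends to zero at infinity. By (7.1), the set $Z=\{|V|\ge\frac14\}$ satisfies
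$$|Z|+\int_Z|V|\le C\big(m^{q}+b^{\frac Q{Q-2}}\big)\le Cm^q,\qquad \int_Z|R|_\varepsilon\le Cb\,m^{\frac1{Q-1}} .\tag{3.4}$$

Choose a smooth function $\Psi$ with $\Psi=0$ on $[-\frac14,\frac14]$ and $\Psi(s+1)=\Psi(s)+1$. Near any point off the edge $\partial\Sigma$, the form $\beta$ is the differential of an integer-valued function. Subtracting that function from $V$ gives a $W^{1,1}$ function with differential $-R$. Since $s-\Psi(s)$ is periodic, it follows that
$$d\big(V-\Psi(V)\big)=-\big(1-\Psi'(V)\big)R\qquad\text{off }\partial\Sigma .$$
The function $V-\Psi(V)$ is bounded, $R$ is locally integrable, and $\partial\Sigma$ has codimension two. So this identity also holds across $\partial\Sigma$. Therefore
$$\beta=d\Psi(V)+\Psi'(V)R .$$

Evaluate this on $\psi\nu$, where $\psi\in C_c^\infty(B_3)$ equals $1$ on $B_2$, and integrate. The field $\psi\nu$ is bounded and has bounded divergence, by (3.1). Hence
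$$\frac m2\le\int_\Sigma|\nu|\,dS\le C\int_Z\big(|V|+|R|_\varepsilon\big).$$
Together with (3.4), this proves (3.3).

*Step 2: passage to the graph.* Apply (3.3) to $\Sigma=\{U=s,\ \varphi\ge r\}$ and integrate in $r$. By the coarea formula, the integral of $b$ is at most
$$C\int_{U=s}\frac{|d\varphi\wedge dU|_\varepsilon}{|DU|}\,dS\le C\int_{U=s}|\delta\varphi|\,dS .$$
With $\kappa=(Q-1)/(Q-2)$, we obtain
$$\Big(\int_{U=s}\varphi^\kappa\,dS\Big)^{1/\kappa}\le C\int_{U=s}(|\delta\varphi|+\varphi)\,dS .\tag{3.5}$$
The divergence theorem and (3.2) also give
$$\int_{U=s}\varphi\,dS\le2\int|\operatorname{div}(\varphi\nu)|\,dx\le C\int(|\delta\varphi|+\varphi)\,d\sigma .\tag{3.6}$$
On each level set, Hölder's inequality gives
$$\int\varphi^q\le\Big(\int\varphi^\kappa\Big)^{1/\kappa}\Big(\int\varphi\Big)^{q-1}.$$
Insert (3.5) and (3.6), and integrate with respect to $ds/\varepsilon$. Since $W/2\le|DU|\le W$ on the support of $\varphi$, the lemma follows. ∎

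For $l\in\mathbb Z$ and $1\le r\le2$, define the window
$$\mathcal C_l(r)=\{x\in B_r:\ |U(x)-l\varepsilon|<r\varepsilon\}.$$
By (3.2), for $r'<r$ there is a cutoff $\chi$ that equals $1$ on $\mathcal C_l(r')$, is supported in $\mathcal C_l(r)$, and satisfies $|\delta\chi|\le C/(r-r')$.

**Lemma 3.2.** *For every $l$,*
$$\sigma(\mathcal C_l(2))+\int_{\mathcal C_l(3/2)}\big(\Phi^2|\delta f|^2+\mu\rho\big)\,d\sigma\le C .\tag{3.7}$$
*Moreover, put $m=(2+a)/a$. Let $\chi$ be a cutoff as above, supported in $\mathcal C_l(3/2)$, and let $\eta:\mathbb R\to[0,1]$ be Lipschitz. Then, for every $k$,*
$$\int_{f>k}\chi^{2m}\eta(f)^2|\delta f|^2\,d\sigma\le C\int_{f>k}\eta(f)^2\big(|\delta\chi|^{2m}+\chi^{2m}\big)\,d\sigma+C\|\eta'\|_\infty^2 .\tag{3.8}$$

*Proof.* Test (2.1) with a cutoff in $x$ times the truncation of $(U-l\varepsilon)/\varepsilon$ to $[-2,2]$. This bounds $\int_{\mathcal C_l(2)}|p|^2/(\varepsilon W)\,dx$. Since $W/\varepsilon\le|p|^2/(\varepsilon W)+1$, we get $\sigma(\mathcal C_l(2))\le C$.

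Let $\varphi$ be Lipschitz with compact support in $B_3$, and let $g\ge0$ be smooth and nondecreasing. Multiply (2.2) by $\varepsilon^{-1}\rho\varphi^2g(f)$ and integrate. The left side becomes
$$-\int\Phi^2\Big((g+g')\varphi^2|\delta f|^2+2g\varphi\,\delta f\cdot\delta\varphi\Big)\,d\sigma .$$
Drop the term containing $g'$ and use Young's inequality. We obtain
$$\int g(f)\varphi^2\big(\Phi^2|\delta f|^2+\Phi^{2+a}+\mu\rho\big)\,d\sigma\le C\int g(f)\big(\Phi^2|\delta\varphi|^2+\varphi^2\big)\,d\sigma .\tag{3.9}$$

The extra power $\Phi^{a}$ on the left removes the unbounded weight on the right. Indeed, for every $\theta>0$,
$$\Phi^2\chi^{2m-2}|\delta\chi|^2\le\theta\,\Phi^{2+a}\chi^{2m}+C_\theta|\delta\chi|^{2m}.$$
Taking $g=1$ and $\varphi=\chi^m$ in (3.9), with $\chi=1$ on $\mathcal C_l(3/2)$, proves (3.7).

For (3.8), let $g$ tend to the indicator of $(k,\infty)$, and take $\varphi=\chi^m\eta(f)$. The term containing $\eta'$ is bounded by (3.7). ∎

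The next estimate allows the gradient to be enormous on part of the graph. This is needed because $K$ may have positive perimeter measure.

**Proposition 3.3.** *There are constants $k_0$ and $\vartheta>0$ such that, for $k\ge k_0$, $L\ge1$ and every $l$,*
$$\sigma\big(\mathcal C_l(\tfrac32)\cap\{k<f<2L\}\big)\le\vartheta
\quad\Longrightarrow\quad
\sigma\big(\mathcal C_l(1)\cap\{k+1\le f\le L\}\big)\le L^{-2}.$$

*Proof.* If $|\nu|\le\frac12$, then $\varepsilon|\tau|\le|p|\le\varepsilon$, so $\rho\le C$. Choose $k_0$ so that $f\ge k_0$ implies $|\nu|>\frac12$. Set
$$r_i=1+2^{-i-1},\qquad k_i=k+1-2^{-i},\qquad L_i=(1+2^{-i})L,$$
$$y_i=\sigma\big(\mathcal C_l(r_i)\cap\{k_i<f<L_i\}\big).$$

Let $\chi$ be a cutoff between the windows of radii $r_{i+1}$ and $r_i$. Let $\eta$ equal $1$ on $(-\infty,L_{i+1}]$, vanish on $[L_i,\infty)$, and be linear in between. The function
$$\varphi=\chi^m\eta(f)\min\{2^{i+1}(f-k_i)_+,1\}$$
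vanishes outside the set defining $y_i$. It equals $1$ on the set defining $y_{i+1}$.

By (3.7), (3.8) and the Cauchy–Schwarz inequality,
$$\int(|\delta\varphi|+\varphi)\,d\sigma\le C^{i+1}(y_i+L^{-2}).$$
Lemma 3.1 therefore gives, for a constant $C_1>1$,
$$y_{i+1}\le C_1^{i+1}(y_i+L^{-2})^q .$$

Put $\gamma=C_1^{-1/(q-1)}$, and choose $\vartheta$ with $2^qC_1\vartheta^{q-1}\le\gamma$. If $y_i\le\vartheta\gamma^i$ and $L^{-2}\le\vartheta\gamma^i$, then $y_{i+1}\le\vartheta\gamma^{i+1}$. At the first index with $\vartheta\gamma^i<L^{-2}$, we thus have $y_i\le L^{-2}$. The set in the conclusion is contained in the set defining $y_i$. ∎

## 4. Proof of Theorem A

We keep the normalization of Section 2, and write $|\nabla w|(S)$ for the horizontal total variation of $w$.

**Step 1: an interpolating function.** Fix $\psi\in C_c^\infty(B_6)$ with $0\le\psi\le1$ and $\psi=1$ on $B_5$. Replace $H$ by $\psi H$. Using Euclidean distance, put
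$$\eta_E=\psi\operatorname{dist}(\cdot,\overline E),\qquad \eta_F=\psi\operatorname{dist}(\cdot,\overline{F^c}).$$
Then $\eta_E+\eta_F>0$ on $B_5\setminus K$. Put $E_0=E\cap B_5$ and $F_0=F\cap B_5$.

Call $w$ *admissible* if it has bounded variation, $0\le w\le1$, and $w=\chi_{E_0}$ outside $\overline{B_4}$. Define
$$\mathcal F(w)=|\nabla w|(S)-\int Hw,\qquad \mathcal E(w)=\mathcal F(w)+\frac12\int\big(\eta_Ew^2+\eta_F(1-w)^2\big).$$

We construct a minimizer of $\mathcal E$ as a limit of smooth solutions. Choose the following smooth data.

- Functions $\eta_E^j\ge0$, $\eta_F^j\ge0$ and $H^j$ that converge uniformly to $\eta_E$, $\eta_F$ and $H$, with bounded Lipschitz constants.
- A nondecreasing function $\pi$ on $\mathbb R$ that vanishes exactly on $[0,1]$.
- Functions $\lambda_j\ge0$ that vanish on $\overline{B_4}$ and tend to infinity locally uniformly outside it.
- Functions $0\le u_j\le1$ with $\int\lambda_j(u_j-\chi_{E_0})^2\le1/j$.

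Set
$$h_j(x,u)=\eta_E^ju-\eta_F^j(1-u)-H^j+j\pi(u)+\frac uj+\lambda_j(u-u_j),$$
and let
$$\mathcal E_j(w)=|\nabla w|(S)+\int\Big(\tfrac12\eta_E^jw^2+\tfrac12\eta_F^j(1-w)^2-H^jw+j\int_0^w\pi+\frac{w^2}{2j}+\tfrac12\lambda_j(w-u_j)^2\Big).$$

Lemma 2.2 gives a smooth solution of (2.1) with $h=h_j$, for every $\varepsilon$. By convexity, it minimizes the functional obtained from $\mathcal E_j$ on replacing total variation by $\int W$. Bounded functions of bounded variation can be approximated by smooth ones with convergence of total variation (Appendix A). We can therefore choose $\varepsilon_j\to0$ so that the solution $U_j$ satisfies
$$\mathcal E_j(U_j)\le\inf_{BV\cap L^\infty}\mathcal E_j+1/j .\tag{4.1}$$

Evaluating the equation at the extrema of $U_j$ gives $j|\pi(U_j)|\le C$. Hence $-1\le U_j\le2$ for large $j$. Moreover, (3.1) holds with $L_0$ independent of $j$ and with $\mu=\mu_j:=\eta_E^j+\eta_F^j$.

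For admissible $w$ we have $\mathcal E_j(w)\to\mathcal E(w)$. By (4.1), compactness and lower semicontinuity, a subsequence of $U_j$ converges in $L^1$ to an admissible minimizer $U$ of $\mathcal E$.

**Step 2: $\chi_E\le U\le\chi_F$ in $B_4$.** The superlevel sets of $\min(U,\chi_{E_0})$ at heights in $(0,1)$ are subsets of $E_0$ that agree with it outside $\overline{B_4}$. Subminimality and the coarea formula give
$$\mathcal F(\min(U,\chi_{E_0}))\ge\mathcal F(\chi_{E_0}).$$
The lattice inequality for total variation then gives $\mathcal F(\max(U,\chi_{E_0}))\le\mathcal F(U)$. Since $\eta_E=0$ almost everywhere on $E$,
$$\mathcal E(\max(U,\chi_{E_0}))\le\mathcal E(U)-\frac12\int_{E\cap B_4}\eta_F(1-U)^2 .$$
By Lemma A.1, $|K|=0$, so $\eta_F>0$ almost everywhere on $E\cap B_4$. As $U$ is a minimizer, $U=1$ there.

The same argument with $\min(U,\chi_{F_0})$ shows that $U=0$ on $B_4\setminus F$.

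**Step 3: selection of good levels.** Let $W_j,\rho_j,f_j,\sigma_j$ be the quantities associated with $U_j$. Only $O(1/\varepsilon_j)$ windows are nonempty. Summing (3.7) over them gives
$$\int_{B_2}W_j\,dx+\int_{B_1}\mu_j\rho_jW_j\,dx\le C .\tag{4.2}$$

Push the measure $W_j\,dx$ on $B_2$ forward by $f_j$. Along a subsequence, these measures converge weakly on $[-\infty,+\infty]$ to a finite measure. Choose $k\ge k_0$ so that the limit gives mass less than $\vartheta/36$ to $[k,+\infty)$. The point $+\infty$ is excluded here and may carry mass. By a diagonal argument, there are $L_j\to\infty$ such that, for large $j$,
$$\int_{B_2\cap\{k<f_j<2L_j\}}W_j\,dx\le\frac\vartheta{36}.$$

Call $l$ *bad* if the hypothesis of Proposition 3.3 fails for $l$, $k$ and $L_j$. Each point lies in at most three windows $\mathcal C_l(3/2)$. So there are at most $1/(12\varepsilon_j)$ bad indices. The set
$$\Gamma_j=[0,1]\setminus\bigcup_{l\ \rm bad}\big[(l-1)\varepsilon_j,(l+1)\varepsilon_j\big]$$
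therefore has measure at least $5/6$. Summing the conclusion of Proposition 3.3 over the other indices gives
$$\int_{B_1\cap\{U_j\in\Gamma_j\}\cap\{k+1\le f_j\le L_j\}}W_j\,dx\le CL_j^{-2}\longrightarrow0 .\tag{4.3}$$

Each half of $[0,1]$ meets $\Gamma_j$ in measure at least $1/3$. Hence there is a $3$-Lipschitz function $\zeta_j$ such that
$$\zeta_j=0\ \text{ outside }(0,1),\qquad \zeta_j(\tfrac12)=1,\qquad \zeta_j'=0\ \text{ a.e. outside }\Gamma_j .$$
Along a subsequence, $\zeta_j$ converges uniformly to a function $\zeta$, and $\zeta_j(U_j)\to\zeta(U)$ in $L^1$.

**Step 4: $\zeta(U)$ has bounded horizontal gradient in $B_1$.** Let $O\Subset B_1\setminus K$ be open. The functions $\mu_j$ have a positive lower bound on $O$ for large $j$. So (4.2) gives
$$\int_{O\cap\{f_j>L_j\}}W_j\,dx\le C_Oe^{-L_j}\longrightarrow0 .$$
Where $f_j<k+1$, we have $W_j\le e^{k+1}$. Combining these facts with (4.3) and lower semicontinuity, we obtain
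$$|\nabla\zeta(U)|(O)\le3e^{k+1}|O| .\tag{4.4}$$

It remains to consider $K$. For almost every $s\in(0,1)$, the set $\{U>s\}$ has finite perimeter, and by Step 2 it lies between $E$ and $F$ in $B_4$. By Lemma A.1, its gradient measure agrees on $K$ with that of $E$. Since $\zeta(U)=\int_0^1\zeta'(s)\chi_{\{U>s\}}\,ds$, it follows that on $B_1$
$$\nabla\zeta(U)\llcorner K=\Big(\int_0^1\zeta'(s)\,ds\Big)\nabla\chi_E\llcorner K=0 .$$
Together with (4.4), this shows that $\nabla\zeta(U)\in L^\infty(B_1)$.

**Step 5: conclusion.** By Step 4, $\zeta(U)$ has a continuous representative in $B_1$. It vanishes almost everywhere on $E$, and $x_0\in\overline E$, so it vanishes at $x_0$. Thus $\zeta(U)<\frac12$ in a neighborhood $O\subset B_1$ of $x_0$. As $\zeta(\frac12)=1$ and $\zeta$ is $3$-Lipschitz,
$$|U-\tfrac12|\ge\tfrac16\qquad\text{a.e. in }O .\tag{4.5}$$

Put $G=\{U>\frac12\}$. By Step 2, $E\subset G\subset F$ in $O$, so $K\cap O\subset\partial G$. By (4.5), $\chi_G$ is a Lipschitz function of $U$ in $O$. In particular $G$ has finite perimeter there.

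Since $\rho_jW_j\ge|\nabla U_j|^2$, estimate (4.2) shows that $\nabla U\in L^2_{\rm loc}(O\setminus K)$. The chain rule and (4.5) give $\nabla\chi_G=0$ in $O\setminus K$. Hence $\partial G\cap O\subset K$. ∎

## 5. Proof of Theorem B

Since $E\subset F$, we have $\partial E\cap\partial F=K$. Let $x_0\in K$, and take $O$ and $G$ from Theorem A. We show that $Y=G\setminus E$ is null near $x_0$. The same argument for the pair $F^c\subset E^c$, with $-H$ in place of $H$, then shows that $F\setminus G$ is null near $x_0$.

By Lemma A.1, we have in $O$
$$\nabla\chi_G=\nabla\chi_E\llcorner K,\qquad \nabla\chi_Y=-\nabla\chi_E\llcorner(O\setminus K).$$
Consequently,
$$P(E,\cdot)=P(G,\cdot)+P(Y,\cdot).\tag{5.1}$$

Both $G$ and $Y$ are almost minimizing in $O$. Indeed, if $G'$ is a competitor for $G$ in $O'\Subset O$, compare $E$ with $G'\setminus Y$. By (5.1),
$$P(G,O')+P(Y,O')\le P(G',O')+P(Y,O')+\Lambda|G\triangle G'| .$$
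For a competitor $Y'$ of $Y$, compare $E$ with $G\setminus Y'$ instead.

Suppose that $x_0\in\overline Y$. Dilate about $x_0$ and pass to a subsequential limit, as in (A3) of the Appendix. We obtain perimeter minimizers $E_\infty$, $G_\infty$ and $Y_\infty$ for a left-invariant metric on $H_n$. They satisfy
$$Y_\infty\subset G_\infty,\qquad \chi_{E_\infty}=\chi_{G_\infty}-\chi_{Y_\infty},$$
and (5.1) passes to the limit. The density estimate (7.0) for $Y$ and $G^c$ shows that
$$0\in K_\infty:=\overline{Y_\infty}\cap\overline{G_\infty^c}.$$

Apply Theorem A to $Y_\infty\subset G_\infty$, with $H=0$. Near $0$, the set $K_\infty$ is the boundary of a set lying between the two. Lemma A.1 then gives
$$\nabla\chi_{Y_\infty}\llcorner K_\infty=\nabla\chi_{G_\infty}\llcorner K_\infty\ne0 .$$
So $P(E_\infty,\cdot)$ vanishes on $K_\infty$, while $P(G_\infty,\cdot)$ does not. This contradicts (5.1). Hence $x_0\notin\overline Y$.

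For the last assertion of the theorem, note that an $H_1$-minimizer is an $H$-subminimizer when $H_1\le H$. Likewise, an $H_2$-minimizer is an $H$-superminimizer when $H\le H_2$. Both are almost minimizing when $H_1$ and $H_2$ are bounded. ∎

## 6. Applications: graphs and uniqueness

*Proof of Corollary C.* Put $E=\{t<u\}$ and $F=\{t<v\}$. In the standard frame, $\nabla\chi_E$ is the image of $(\nabla u+z^\perp)\,dz$ under $z\mapsto(z,u(z))$.

Let $N$ be the field associated with $u$. Mollify it in $z$, and regard the result $N_r$ as a horizontal field independent of $t$. If $E'\subset E$ and $E\setminus E'\Subset O\Subset\mathcal D\times\mathbb R$, then
$$\int_{E\setminus E'}\operatorname{div}N_r\le-\int_ON_r\cdot\nabla\chi_E+P(E',O).$$
Letting $r\to0$ gives
$$P(E,O)+\int_{E\setminus E'}h\le P(E',O).$$
Thus $E$ is a $(-h)$-subminimizer. In the same way, $F$ is a $(-h)$-superminimizer. The set $K$ is the part of the graph lying over $\{u=v\}$.

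Suppose $u(z_0)=v(z_0)$, and apply Theorem A at the corresponding point. Take a product neighborhood $\mathcal D'\times I\subset O$, where $\mathcal D'$ is a ball about $z_0$ and $I$ is an interval containing $u(\mathcal D')\cup v(\mathcal D')$. The function $\chi_G$ is locally constant on $(\mathcal D'\times I)\setminus K$. It equals $1$ below the graph of $u$ and $0$ above the graph of $v$.

If $u<v$ somewhere in $\mathcal D'$, then $(\mathcal D'\times I)\setminus K$ is connected, which is impossible. So $\{u=v\}$ is open. It is also closed, and $\mathcal D$ is connected. ∎

For a $C^2$ function and $n\ge2$, the singular set is closed and has zero $(2n-1)$-dimensional measure [CHMY, Lemma 5.4]. A divergence inequality for a bounded field extends across such a set by a cutoff argument. This proves the remark after Corollary C.

*Proof of Corollary D.* The set $E'$ is also a minimizer. By the lattice inequality, so are $E_1=E\cap E'$ and $E_2=E\cup E'$. These two sets agree outside a compact subset of $\Omega$.

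By Theorem B, $K=\partial E_1\cap\partial E_2$ is relatively open in each $\partial E_i$. Hence $Z_i=\partial E_i\setminus K$ is compact and relatively open in $\partial E_i$.

Suppose $Z_i\neq\emptyset$. Choose a neighborhood $O'\Subset\Omega$ of $Z_i$ whose closure meets $\partial E_i$ only in $Z_i$. Then $\chi_{E_i}$ is locally constant near $\partial O'$. Inside $O'$, replace $E_i$ by its Heisenberg dilate with a factor $r<1$ close to $1$. This is an admissible competitor, and its perimeter in $O'$ is $r^{Q-1}P(E_i,O')$. That contradicts minimality.

Thus $\partial E_1=\partial E_2=K$, and the two sets agree near $K$. The function $\chi_{E_2}-\chi_{E_1}$ has zero horizontal gradient and compact support. It therefore vanishes, and $E=E'$. ∎

## 7. Appendix

### A: Sets of finite perimeter

In a Darboux chart, our perimeter is locally comparable to the standard perimeter of $H_n$. The two gradient measures differ by a smooth invertible matrix. We use the following known facts.

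**(A1)** The coarea formula, the lattice inequality, and lower semicontinuity of total variation hold. Bounded sets of $BV$ are locally compact in $L^1$. Bounded $BV$ functions are $L^1$ limits of uniformly bounded smooth functions whose total variations converge. Sets of finite measure in $H_n$ satisfy $|E|^{(Q-1)/Q}\le CP(E,H_n)$. See [GN] and the references there.

**(A2)** For a set $G$ of locally finite perimeter in $H_n$, the standard gradient measure is
$$\nabla\chi_G=c_n\,\nu_G\,\mathcal S^{Q-1}\llcorner\partial^*G .$$
Here $\partial^*G$ is the reduced boundary and $\mathcal S^{Q-1}$ is the spherical Hausdorff measure. At each point of $\partial^*G$, the blow-up of $G$ is the vertical half-space with inner normal $\nu_G$. Moreover, $\mathcal S^{Q-1}$-almost every point where both $G$ and $G^c$ have positive upper density belongs to $\partial^*G$. See [FSS].

**(A3)** The blow-ups of an almost minimizing set at a point subconverge in $L^1_{\rm loc}$ to a perimeter minimizer, and their perimeter measures converge weakly. This is the usual cut-and-paste compactness theorem; see [Ma, Chapter 21], and [MV] for $H_n$. In our setting, the rescaled metrics and volumes converge locally uniformly to left-invariant ones. The comparison inequalities therefore acquire only factors $1+o(1)$.

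Suppose $E$ is an $H$-subminimizer with $H$ locally bounded, or is almost minimizing. Then, for $x\in\overline E$ and small $r$,
$$m(r):=|E\cap B(x,r)|\ge c\,r^Q,\tag{7.0}$$
where $B(x,r)$ is the Carnot–Carathéodory ball. Indeed, comparison with $E\setminus B(x,r)$ gives $P(E\cap B(x,r),H_n)\le C(m'(r)+m(r))$ for almost every small $r$. The isoperimetric inequality then gives $m^{(Q-1)/Q}\le Cm'$, and integration proves (7.0).

**Lemma A.1.** *In the setting of Theorem A, $|K|=0$. If $G$ has locally finite perimeter and $E\subset G\subset F$ in an open set, then in that set*
$$\nabla\chi_G\llcorner K=\nabla\chi_E\llcorner K .$$

*Proof.* By (7.0), applied to $E$ and $F^c$, both sets have positive lower density at every point of $K$. The Lebesgue density theorem gives $|K|=0$.

By (A2), $\mathcal S^{Q-1}$-almost every point of $K$ lies in $\partial^*E\cap\partial^*G$. At such a point the two blow-ups are nested half-spaces through the origin, so they coincide. The representation formula in (A2) finishes the proof. ∎

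### B: A homotopy formula

Here $X_1,\dots,X_{2n}$ is the standard left-invariant frame of $H_n$, and $d$ also denotes the gauge distance. For a finite positive measure $\mathfrak m$ and $s=1,2$, put
$$I_s\mathfrak m(x)=\int d(x,y)^{s-Q}\,d\mathfrak m(y).$$
The standard potential estimates are
$$|\{I_s\mathfrak m>\lambda\}|\le C\big(\|\mathfrak m\|/\lambda\big)^{\frac Q{Q-s}},\qquad \int_ZI_1\mathfrak m\le C\|\mathfrak m\|\,|Z|^{1/Q}.\tag{7.1}$$

Decompose a $1$-form and its differential as
$$\beta=\beta_H+\beta_T\Theta,\qquad d\beta=B+\Theta\wedge\gamma,$$
where $\beta_H$, $B$ and $\gamma$ are horizontal. Put
$$|\beta|_\varepsilon=|\beta_H|+\varepsilon|\beta_T|,\qquad |d\beta|_\varepsilon=|B|+\varepsilon|\gamma| .$$
On $B_3$, these norms are uniformly equivalent to those defined by the frame of Section 2.

**Lemma B.1.** *Suppose $n\ge2$. Let $\beta$ have compact support, and suppose the coefficients of $\beta$ and $d\beta$ are finite measures. Then $\beta=dV+R$, where $V$ and $R$ are locally integrable and*
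$$|V|\le C\big(I_1|\beta_H|+I_2|B|\big),\qquad |R|_\varepsilon\le CI_1|d\beta|_\varepsilon .$$
*The constant depends only on $n$.*

*Proof.* First let $\beta$ be smooth. For $g=(z,t)$, put $g_r=(rz,r^2t)$, and let $\mathsf R_r$ be right translation by $g_r$. The velocity of $r\mapsto xg_r$ is the left-invariant field
$$Z_r=z\cdot X+2rtT .$$
The differential of $\mathsf R_r$ fixes $T$ and sends $X_i$ to $X_i+r\ell_i(z)T$, where $\ell_i$ is linear.

Choose a smooth probability density $\varrho$ supported in $B_1$. Integrate Cartan's formula against $\varrho(g)\,dg$ and over $0<r<\infty$. The averages of $\mathsf R_r^*\beta$ tend to zero as $r\to\infty$. We obtain $\beta=dV+R$, with
$$V=-\int_0^\infty\!\!\int\mathsf R_r^*(\iota_{Z_r}\beta)\,\varrho\,dg\,dr,\qquad R=-\int_0^\infty\!\!\int\mathsf R_r^*(\iota_{Z_r}d\beta)\,\varrho\,dg\,dr .$$

Let $\mathcal I_s(\varphi)$ denote any finite sum of expressions
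$$\int_0^\infty r^{s-1}\int\varphi(xg_r)\,\omega(g)\,dg\,dr,\qquad \omega\in C_c^\infty(B_1),$$
applied to the components of $\varphi$. A change of variables gives $|\mathcal I_s(\varphi)|\le CI_s|\varphi|$. Integration by parts in $g$ shows that $\mathcal I_2(X_k\varphi)$ has the form $\mathcal I_1(\varphi)$. In this notation,
$$V=\mathcal I_1(\beta_H)+\mathcal I_2(\beta_T),\qquad R_H=\mathcal I_1(B)+\mathcal I_2(\gamma),\qquad R_T=\mathcal I_1(\gamma).$$

Let $d_H$ denote the horizontal part of the exterior derivative. Then
$$B=d_H\beta_H+\beta_T\,d\Theta,\qquad d_HB+d\Theta\wedge\gamma=0 .$$
The first identity expresses $\beta_T$, with constant coefficients, in terms of $B$ and the derivatives $X_k\beta_H$.

Since $n\ge2$, exterior multiplication by $d\Theta$ is injective on horizontal $1$-forms. The second identity therefore expresses $\gamma$, with constant coefficients, in terms of the derivatives $X_kB$. Hence
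$$V=\mathcal I_1(\beta_H)+\mathcal I_2(B),\qquad R_H=\mathcal I_1(B),\qquad R_T=\mathcal I_1(\gamma),$$
which gives the stated bounds.

These operators are right convolutions with locally integrable kernels. They commute with left mollification, so the result extends to measure coefficients. ∎

## References

[BFP] A. Baldi, B. Franchi and P. Pansu, *$L^1$-Poincaré inequalities for differential forms on Euclidean spaces and Heisenberg groups*, Adv. Math. 366 (2020), 107084.

[BG] F. Baudoin and N. Garofalo, *Curvature-dimension inequalities and Ricci lower bounds for sub-Riemannian manifolds with transverse symmetries*, J. Eur. Math. Soc. 19 (2017), 151–219.

[BFF] G. Bombardieri, M. Fogagnolo and V. Franceschi, *Mean-convex horizontal mean curvature flow in the Heisenberg group*, arXiv:2610.38929.

[BDM] E. Bombieri, E. De Giorgi and M. Miranda, *Una maggiorazione a priori relativa alle ipersuperfici minimali non parametriche*, Arch. Rational Mech. Anal. 32 (1969), 255–267.

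[Bo] J.-M. Bony, *Principe du maximum, inégalité de Harnack et unicité du problème de Cauchy pour les opérateurs elliptiques dégénérés*, Ann. Inst. Fourier 19 (1969), 277–304.

[CCM] L. Capogna, G. Citti and M. Manfredini, *Smoothness of Lipschitz minimal intrinsic graphs in Heisenberg groups $\mathbb H^n$, $n>1$*, J. Reine Angew. Math. 648 (2010), 75–110.

[CCN] V. Caselles, A. Chambolle and M. Novaga, *Regularity for solutions of the total variation denoising problem*, Rev. Mat. Iberoam. 27 (2011), 233–252.

[CCHY] J.-H. Cheng, H.-L. Chiu, J.-F. Hwang and P. Yang, *Strong maximum principle for mean curvature operators on subriemannian manifolds*, arXiv:1611.02384.

[CHMY] J.-H. Cheng, J.-F. Hwang, A. Malchiodi and P. Yang, *Minimal surfaces in pseudohermitian geometry*, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 4 (2005), 129–177.

[CHY] J.-H. Cheng, J.-F. Hwang and P. Yang, *Existence and uniqueness for $p$-area minimizers in the Heisenberg group*, Math. Ann. 337 (2007), 253–293.

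[FF] H. Federer and W. H. Fleming, *Normal and integral currents*, Ann. of Math. 72 (1960), 458–520.

[FSS] B. Franchi, R. Serapioni and F. Serra Cassano, *Rectifiability and perimeter in the Heisenberg group*, Math. Ann. 321 (2001), 479–531.

[GN] N. Garofalo and D.-M. Nhieu, *Isoperimetric and Sobolev inequalities for Carnot–Carathéodory spaces and the existence of minimal surfaces*, Comm. Pure Appl. Math. 49 (1996), 1081–1144.

[GT] D. Gilbarg and N. S. Trudinger, *Elliptic Partial Differential Equations of Second Order*, 2nd ed., Springer, 1983.

[I1] T. Ilmanen, *Elliptic regularization and partial regularity for motion by mean curvature*, Mem. Amer. Math. Soc. 108 (1994), no. 520.

[I2] T. Ilmanen, *A strong maximum principle for singular minimal hypersurfaces*, Calc. Var. Partial Differential Equations 4 (1996), 443–467.

[Ma] F. Maggi, *Sets of Finite Perimeter and Geometric Variational Problems*, Cambridge University Press, 2012.

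[MV] R. Monti and D. Vittone, *Height estimate and slicing formulas in the Heisenberg group*, Anal. PDE 8 (2015), 1421–1454.

[Mo] M. P. Moschen, *Principio di massimo forte per le frontiere di misura minima*, Ann. Univ. Ferrara 23 (1977), 165–168.

[Ru] M. Rumin, *Formes différentielles sur les variétés de contact*, J. Differential Geom. 39 (1994), 281–330.

[Si] L. Simon, *A strict maximum principle for area minimizing hypersurfaces*, J. Differential Geom. 26 (1987), 327–335.

[SW] B. Solomon and B. White, *A strong maximum principle for varifolds that are stationary with respect to even parametric elliptic functionals*, Indiana Univ. Math. J. 38 (1989), 683–691.
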